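\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hyp}{\mathcal K}

\title[Prime Flows and Quasi-Factors]{Prime Flows and Quasi-Factors for Countable Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every countably infinite discrete group $G$, we construct a free minimal Cantor flow $X$, topologically mixing of all orders, whose quasi-factors other than $\{X\}$ consist of finite subsets of orbits of the FC-centre of $G$.
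This determines all minimal flows, metrizable or not, that are disjoint from $X$.
When the FC-centre is trivial or infinite, any two points in different orbits of the FC-centre have a dense orbit in $X\times X$.
We deduce that $G$ has a faithful prime minimal flow if and only if it has no non-trivial finite normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $G$ be a countably infinite discrete group, and let $e$ be its identity.
By a $G$-flow we mean a non-empty compact Hausdorff space on which $G$ acts by homeomorphisms.
Two minimal flows $X$ and $Y$ are disjoint, written $X\perp Y$, when $X\times Y$ is minimal.
Furstenberg~\cite{F67} modelled this notion on coprimality of integers, with factors in the role of divisors.
The analogy is imperfect: minimal flows without a common factor need not be disjoint, even for $G=\mathbb Z$~\cite{GW83}.

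We ask whether an arbitrary group has flows that behave like prime numbers.
This can mean two things.
First, a non-trivial flow is called \emph{prime} if every factor map from it onto a non-trivial flow is an isomorphism.
For a minimal Cantor flow $X$, this says that the return-time set
\[
N_G(x,U):=\{g\in G:gx\in U\}
\]
determines the point $x$, whichever clopen set $\varnothing\ne U\subsetneq X$ is used.
Second, one may ask that $X$ be disjoint from every minimal flow that it does not divide.

For $G=\mathbb Z$ both properties are classical.
Furstenberg, Keynes, and Shapiro~\cite{FKS73} constructed infinite prime flows that are disjoint from all minimal flows other than their extensions.
Del Junco~\cite{dJ87} introduced topological minimal self-joinings, and King~\cite{K90} constructed a doubly minimal flow, in which any two points from different orbits have a dense orbit in the square.
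Such flows were studied further by Weiss~\cite{W98}, Hochman~\cite{H08}, and Glasner and Weiss~\cite{GW15}.
Recently Bitar, Donoso, and Petite~\cite{BDP26} considered a version of double minimality for countable groups.
They gave examples for $\mathbb Z^d$, and showed that the property implies primeness when the group is finitely generated and its centre is torsion-free and acts faithfully.

For arbitrary groups, the known results produce disjoint partners.
Glasner, Tsankov, Weiss, and Zucker~\cite[Theorem~1.2]{GTWZ21} found, for each metrizable minimal flow, a free minimal flow disjoint from it.
In their study of return-time sets of minimal points, Li and Yang~\cite{LY26} showed that the partner can be taken to be a strongly mixing Cantor flow.
Neither result describes the factors of the partner, or the class of flows disjoint from it.
We construct a partner for which that class is completely determined, and we identify the groups that have faithful prime flows.

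One obstruction has to be built into the statements.
Let $\Delta$ be the \emph{FC-centre} of $G$, that is, the normal subgroup of elements with finite conjugacy class.
The group is called ICC when $\Delta=\{e\}$.
Write $\Hyp(X)$ for the flow of non-empty closed subsets of $X$, with the Vietoris topology.
Its minimal subflows are the \emph{quasi-factors} of $X$, introduced by Glasner~\cite{G75}.
A non-empty finite set $F\subseteq\Delta$ has finitely many conjugates, so
\[
X_F:=\{(gFg^{-1})x:g\in G,\ x\in X\}
\]
is a subflow of $\Hyp(X)$ for every flow $X$.
Likewise, for $k\in\Delta$ the orbit of $(x,kx)$ stays in a finite union of graphs.

We say that $X$ is \emph{topologically mixing of all orders} if, for all non-empty open sets $U_1,\dots,U_m$, there is a finite $K\subseteq G$ such that
$\bigcap_lg_l^{-1}U_l\neq\varnothing$ whenever $g_lg_{l'}^{-1}\notin K$ for all $l\ne l'$.
The case $m=2$ is topological strong mixing.
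Our basic result is the following.

\begin{maintheorem}\label{thm:main}
For every countably infinite group $G$ there is a free minimal $G$-flow on a Cantor space $X$, topologically mixing of all orders, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The quasi-factors of $X$ are exactly $\{X\}$ and the flows $X_F$, where $F\subseteq\Delta$ is finite and non-empty.
\item If $\Delta$ is trivial or infinite, then every pair $(x,x')$ with $x'\notin\Delta x$ has a dense orbit in $X\times X$.
\end{enumerate}
Moreover, $X$ can be chosen disjoint from any prescribed metrizable minimal $G$-flow.
\end{maintheorem}

King~\cite{K90} showed that the analogue of (2) for four points fails in every infinite $\mathbb Z$-flow.
Property (1) concerns arbitrarily many points at once and holds for every group.
It yields a topological counterpart of the disjointness theorem of del Junco and Rudolph for simple measure-preserving actions~\cite{dJR87}.
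Recall from~\cite{AG77} that an extension $Y^*\to Y$ of minimal flows is \emph{highly proximal} if every non-empty open subset of $Y^*$ contains a fibre.
For metrizable flows this means that the extension is almost one-to-one.

\begin{maintheorem}\label{thm:disjoint}
Let $X$ be as in Theorem~\ref{thm:main}, and let $Y$ be any minimal $G$-flow.
The following assertions are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X$ and $Y$ are not disjoint.
\item Some $X_F$ is a factor of a highly proximal extension of $Y$.
\end{enumerate}
If $\Delta$ is the centre of $G$, they are also equivalent to the following.
\begin{enumerate}[label=\textup{(\arabic*)},start=3]
\item $X$ has a non-trivial common factor with a highly proximal extension of $Y$.
\end{enumerate}
If, in addition, the centre is torsion-free, then the common factor is $X$ itself.
\end{maintheorem}

The last sentence applies, for example, to all ICC groups and all torsion-free abelian groups.
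For the first meaning of primeness we obtain a complete characterization.
Here $2^G$ carries the shift action $(gx)(h)=x(hg)$.

\begin{maintheorem}\label{thm:prime}
For a countably infinite group $G$, the following assertions are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $G$ has no non-trivial finite normal subgroup.
\item There exists a faithful prime minimal $G$-flow.
\item There exists $e\in A\subseteq G$ such that $\one_A$ is a minimal point of $2^G$, and $\cl{G\one_A}$ is free, prime, and topologically mixing of all orders.
\end{enumerate}
\end{maintheorem}

Frisch, Tamuz, and Vahidi Ferdowsi~\cite{FTV19} proved that every countable ICC group has a faithful minimal proximal flow, and a free one was obtained in~\cite{GTWZ21}.
For these groups, the orbit of a pair of distinct points of $X$ approaches every point of the square, and not only the diagonal; see Corollary~\ref{cor:icc}.

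The flow $X$ is an inverse limit of subshifts of maximal independent sets.
Each level is coded into the preceding one by tiles that carry random patterns.
The use of a random pattern, with a union bound over polynomially many offsets and a packing by tiles of two sizes, comes from~\cite{FTV19}.
We use an independent pattern for each type of tile, and arbitrarily many sizes, in order to compare many points at once.
The gaps between tiles are filled by a local rule, so any difference between two points can be traced to a large tile.
The device that gives mixing adapts the guard blocks of~\cite{LY26}.

Section~\ref{sec:preliminaries} collects the facts about groups, flows, and independent sets that we need.
Section~\ref{sec:recoding} carries out one step of the construction.
Section~\ref{sec:limit} passes to the limit and proves Theorem~\ref{thm:main}.
Section~\ref{sec:applications} derives Theorems~\ref{thm:disjoint} and~\ref{thm:prime}.

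\section{Preliminaries}\label{sec:preliminaries}

\subsection{Subsets of groups}

A \emph{normal set} is a finite, symmetric, conjugation-invariant subset of $G$ containing $e$.
Normal sets lie in $\Delta$, and every finite subset of $\Delta$ lies in a normal set.
The first lemma is a variant of the switching elements of~\cite{FTV19}.

\begin{lemma}\label{lem:switching}
Let $P\subseteq G$ be finite and let $r\ge1$.
There is a set $S\ni e$ of $r$ elements such that, for all $h\in G$ and $k\in P\setminus\Delta$, at most one $\sigma\in S$ satisfies $\sigma h\sigma^{-1}=k$.
\end{lemma}

\begin{proof}
The centralizers $C_G(k)$, $k\in P\setminus\Delta$, have infinite index.
By Neumann's lemma~\cite[Lemma~4.1]{N54}, a group is not covered by finitely many cosets of subgroups of infinite index.
We can therefore choose the elements of $S$ successively, starting with $e$, so that they lie in distinct right cosets of each $C_G(k)$.
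If $\sigma h\sigma^{-1}=\sigma'h\sigma'^{-1}=k$, then $\sigma'\sigma^{-1}\in C_G(k)$, and hence $\sigma=\sigma'$.
\end{proof}

\begin{lemma}\label{lem:doubling}
If $\Delta$ is infinite, there is a family $\mathcal M$ of normal sets of unbounded cardinality such that
\[
\sup_{M\in\mathcal M}\frac{|M^r|}{|M|}<\infty\qquad\text{for every }r\ge1.
\]
\end{lemma}

\begin{proof}
If every normal set generates a finite subgroup, let $\mathcal M$ consist of these subgroups.
Otherwise some normal set $E$ generates an infinite group $L$.
The centre of $L$ is the intersection of the centralizers in $L$ of the elements of $E$, so it has finite index.
Thus $L$ contains $\mathbb Z^d$ with finite index for some $d\ge1$, and $|E^t|/t^d$ is bounded above and below by positive constants.
Take $\mathcal M=\{E^t:t\ge1\}$.
\end{proof}

\subsection{Topological dynamics}

Let $U_1,\dots,U_m$ be subsets of a flow.
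A finite set $K\subseteq G$ is a \emph{mixing set} for them if
\[
\bigcap_{l\in I}g_l^{-1}U_l\ne\varnothing
\]
whenever $I\subseteq\{1,\dots,m\}$ and $g_lg_{l'}^{-1}\notin K$ for all distinct $l,l'\in I$.

\begin{lemma}\label{lem:finite_index}
Let $X$ be a free, minimal, topologically strongly mixing $G$-flow.
Then every subgroup of finite index acts minimally on $X$.
Moreover, each $X_F$ is a quasi-factor, and its members have exactly $|F|$ points.
\end{lemma}

\begin{proof}
It suffices to treat a normal subgroup $L$ of finite index.
The translates of an $L$-minimal set form a finite clopen partition of $X$ into $L$-minimal sets.
Since $L$ is infinite, strong mixing forces this partition to be trivial.

In particular, the centralizer of a conjugate $F'$ of $F$ acts minimally on $\{F'x:x\in X\}$.
The group $G$ permutes these finitely many sets transitively, and their union is $X_F$.
Hence $X_F$ is minimal.
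The assertion about cardinality follows from freeness.
\end{proof}

The next result is the separated covering property.
It is used only for the last assertion of Theorem~\ref{thm:main}.

\begin{theorem}[{\cite[Theorem~6.2]{GTWZ21}}]\label{thm:scp}
Let $Y$ be a minimal $G$-flow, let $O\subseteq Y$ be non-empty and open, and let $K\subseteq G$ be finite.
There is a finite $F\subseteq G$ such that $F^{-1}O=Y$ and $f'f^{-1}\notin K$ for all distinct $f,f'\in F$.
\end{theorem}

\subsection{Subshifts of maximal independent sets}

A \emph{$G$-graph} is a locally finite simple graph $\Gamma$ on a vertex set $Q\times G$, with $Q$ finite and non-empty, that is invariant under the right translations $(q,h)g=(q,hg)$.
We call $h$ the \emph{position} of $(q,h)$.
A \emph{range} of $\Gamma$ is a finite symmetric set $D\ni e$ such that the neighbours of any vertex $(q,h)$ have positions in $Dh$.
Every $G$-graph has a range.

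For $z\subseteq Q\times G$, $g\in G$, and $F\subseteq G$, put
\[
gz:=zg^{-1},\qquad z|_F:=z\cap(Q\times F).
\]
The first formula is the shift action on $2^{Q\times G}$.
Note that $(gz)|_F=(gz')|_F$ if and only if $z|_{Fg}=z'|_{Fg}$.

Let $Z(\Gamma)$ be the set of maximal independent sets of $\Gamma$.
Independence and maximality are local conditions, so $Z(\Gamma)$ is a subshift.
A subset $U\subseteq Z(\Gamma)$ is \emph{determined by} $F$ if membership of $z$ in $U$ depends only on $z|_F$.
For a finite independent set $J$, the clopen set
\[
[J]:=\{z\in Z(\Gamma):J\subseteq z\}
\]
is non-empty, because $J$ extends to a maximal independent set.

\begin{lemma}\label{lem:mis}
Let $\Gamma$ be a $G$-graph with range $D$, and let $F\subseteq G$ be finite.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $z,z'\in Z(\Gamma)$ and $z|_{DF}\subseteq z'$, then $z|_F=z'|_F$.
In particular, the sets $[J]$ form a basis of $Z(\Gamma)$.
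\item Let $J_1,\dots,J_m\subseteq Q\times F$ be independent, and suppose that $g_lg_{l'}^{-1}\notin F^{-1}DF$ for $l\ne l'$.
Then $J=\bigcup_lJ_lg_l$ is independent, and $[J]=\bigcap_lg_l^{-1}[J_l]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A vertex of $Q\times F$ outside $z$ has a neighbour in $z|_{DF}$, so it lies outside $z'$.

(2) An edge between $J_lg_l$ and $J_{l'}g_{l'}$ gives $fg_l\in Df'g_{l'}$ for some $f,f'\in F$.
This is excluded for $l\neq l'$.
Finally, $J_lg_l\subseteq z$ if and only if $J_l\subseteq g_lz$.
\end{proof}

\section{Recoding by random tiles}\label{sec:recoding}

This section contains the inductive step of the construction.

\subsection{Tile systems}

A \emph{tile system of height $n$} on a flow $Z$ consists of the following data:
\begin{itemize}
\item finite sets $e\in T_0\subseteq T_1\subseteq\dots\subseteq T_n\subseteq G$;
\item a finite set $\Theta$ of \emph{types}, each type $\tau$ having a \emph{scale} $s(\tau)\in\{0,\dots,n\}$;
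\item for each $z\in Z$, a subset of $\Theta\times G$, whose elements are the \emph{tiles of $z$}.
\end{itemize}
We require that $(\tau,c)$ be a tile of $gz$ if and only if $(\tau,cg)$ is a tile of $z$.

The \emph{domain} of $(\tau,c)$ is $T_{s(\tau)}c$, and a tile \emph{covers} every subset of its domain.
Tiles of scale $n$ are called \emph{large}.
For a normal set $E$, the tiles $(\tau,c)$ and $(\tau',c')$ are \emph{$E$-close} if $\tau=\tau'$ and $c^{-1}c'\in E$.
This relation is reflexive and symmetric.

\subsection{A recoding proposition}

The main point of the next proposition is part (e): overlapping tiles that are not close display every prescribed combination of patterns.

\begin{proposition}\label{prop:step}
Let $\Gamma$ be a $G$-graph, let $P\subseteq G$ be finite with $e\in P$, and let $n\ge2$.
There are a $G$-graph $\Gamma'$, a continuous equivariant map $\phi\colon Z(\Gamma')\to Z(\Gamma)$, a finitely generated subgroup $H\supseteq P$, and a tile system of height $n$ on $Z(\Gamma')$ with the following properties.
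\begin{enumerate}[label=\textup{(\alph*)}]
\item For every independent set $J$ of $\Gamma$ with $|J|\le n$, there is an independent set $J'$ of $\Gamma'$ with $|J'|=|J|$ and $\phi([J'])\subseteq[J]$.
\item No element of $P\setminus\{e\}$ has a fixed point in $Z(\Gamma')$, and $\phi(z)|_H$ depends only on $z|_H$.
\item Every $z$ has a large tile.
For every $z$, every $s<n$, and every $g\in G$, some tile of $z$ covers a set $T_sg'\subseteq T_{s+1}g$.
\item If $z$ and $z'$ have a common tile covering $T_0g$, then $\phi(z)|_{Pg}=\phi(z')|_{Pg}$.
\item Let $m\le n$, and let $U_1,\dots,U_m\subseteq Z(\Gamma)$ be determined by $P$ and have a mixing set $K\subseteq P$.
Let $E\supseteq K\cap\Delta$ be a normal set, and let $t_l$ be a tile of $z_l$ for $1\le l\le m$.
Suppose that $t_1,\dots,t_m$ cover a common set $T_0g$, and that $t_l$ and $t_{l'}$ are not $E$-close for $l\ne l'$.
Then some $h\in G$ satisfies $h\phi(z_l)\in U_l$ for all $l$.
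\item Suppose that $\Delta$ is trivial or infinite, and let $E\subseteq P$ be a normal set.
If every large tile of $z$ is $E$-close to a tile of $z'$, then $z|_H=(kz')|_H$ for some $k\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q\times G$ be the vertex set of $\Gamma$, and let $D$ be a range.
Take $S$ from Lemma~\ref{lem:switching} with $|S|=n^2|P|+1$.

The construction depends on one more finite symmetric set $M\ni e$.
If $\Delta$ is infinite, we take $M$ from the family $\mathcal M$ of Lemma~\ref{lem:doubling}; otherwise $M$ is arbitrary.
In Step~4 we shall choose $|M|$ large.
The constants implied by $O(\cdot)$ do not depend on $M$.

\medskip
\noindent\textbf{Step 1: The shapes.}
Put
\[
A=SM,\qquad T_0=D^2PA.
\]
Given $T_s$ with $s<n$, choose a set $R_s\ni e$ of $3n+1$ elements such that the sets $T_sr$, $r\in R_s$, are pairwise disjoint.
This is possible because $G$ is infinite.
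Put
\[
T_{s+1}=T_sT_s^{-1}T_sR_s .
\]
The sets $T_s$ increase.
For $s\le s'$, the set $T_{s'}$ is a union of right translates of $T_s$.

Write $T=T_n$.
Choose $R\subseteq G\setminus T$ with $|R|=3n$ such that
\begin{equation}\label{eq:R}
b^{-1}b'\notin(T^{-1}T)^2\qquad\text{for all distinct }b,b'\in R.
\end{equation}
Put
\[
B=(T\cup T^{-1}\cup R\cup R^{-1})^4,\qquad H=\langle B\rangle.
\]
Note that $D\cup P\cup M\subseteq T\subseteq B$.

Let $F$ be the union of $D,P,S,R_0,\dots,R_{n-1},R$ and their inverses.
Then $|F|=O(1)$, and $B^4\subseteq(F\cup M)^r$ for an integer $r$ depending only on $n$.
When $M$ is a normal set, $(F\cup M)^r\subseteq F^rM^r$.
Consequently,
\begin{equation}\label{eq:growth}
|B^4|\le(2|M|)^{O(1)},\qquad\text{and}\qquad |B^4|=O(|M|)\ \text{ if $\Delta$ is infinite.}
\end{equation}

\medskip
\noindent\textbf{Step 2: The graph $\Gamma'$.}
Let $Q'=\{0,1,\dots,|B^3|\}\times Q\times R$.
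A vertex $(i,q,b;c)\in Q'\times G$ has \emph{colour} $i$ and position $c$.
Its \emph{rider} is the vertex $(q,bc)$ of $\Gamma$.
Distinct vertices $(i,q,b;c)$ and $(i',q',b';c')$ are adjacent in $\Gamma'$ if at least one of the following holds:
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $Tc\cap Tc'\ne\varnothing$, or $b'c'\in Tc$, or $bc\in Tc'$;
\item their riders are adjacent in $\Gamma$;
\item $b=b'$, and some right translate of $T$ contains both $bc$ and $bc'$;
\item $i=i'$ and $c'c^{-1}\in B^3$.
\end{enumerate}
Each of (E1)--(E3) implies $c'c^{-1}\in B$.
All four conditions are symmetric and invariant under right translation, so $\Gamma'$ is a $G$-graph.
We call the positions of the vertices of $z\in Z(\Gamma')$ the \emph{markers} of $z$.

\medskip
\noindent\textbf{Claim 1.}
Let $z\in Z(\Gamma')$ and $g\in G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $Bg$ contains a marker of $z$.
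\item If $d\in B\setminus\{e\}$, then $(dz)|_B\ne z|_B$.
\item At most $3n$ vertices of $z$ have a rider with position in $Tg$.
\end{enumerate}

\begin{proof}[Proof of Claim 1]
(i) By (E1), each position carries at most one vertex of $z$.
Hence some colour does not occur in $z|_{B^3g}$.
A vertex with that colour and position $g$ is not in $z$, so it has a neighbour in $z$.
The adjacency cannot come from (E4), and the neighbour therefore has position in $Bg$.

(ii) Choose a vertex $(u,c)\in z$ with $u\in Q'$ and $c\in B$.
If $(dz)|_B=z|_B$, then $(u,cd)\in z$.
Since $cdc^{-1}\in B^3\setminus\{e\}$, these two vertices are adjacent by (E4), a contradiction.

(iii) By (E3), there is at most one such vertex for each $b\in R$.
\end{proof}

Part (ii) gives the first half of (b).
It also shows that $\chi_z(g):=(gz)|_B$ satisfies
\begin{equation}\label{eq:colouring}
\chi_z(g')\ne\chi_z(g)\qquad\text{whenever }g'\in Bg\setminus\{g\}.
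\end{equation}
Fix an ordering of the finitely many possible values of the functions $\chi_z$.

\medskip
\noindent\textbf{Step 3: The tiles.}
Put $W=B^3$ if $\Delta$ is infinite, and $W=\{e\}$ otherwise.
For each marker $c$ of $z$, declare $\bigl((cz)|_W,c\bigr)$ to be a large tile of $z$.
By (E1) and $R\cap T=\varnothing$, the domains of these tiles are pairwise disjoint and contain no position of a rider of $z$.

There is a single type of each scale $s<n$, which we denote by $s$.
We add tiles of these types in finitely many rounds.
Take $s=n-1,\dots,0$ in this order and, for each $s$, run through the possible values $\alpha$ of $\chi_z$.
In the round $(s,\alpha)$, add all tiles $(s,c)$ with $\chi_z(c)=\alpha$ for which $T_sc$ avoids the positions of the riders of $z$ and the domains of all earlier tiles.
Since $T^{-1}T\subseteq B$, property~\eqref{eq:colouring} shows that the tiles added in one round have disjoint domains.
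The procedure is equivariant.
Let $\Theta$ be the set of all types that occur.

We check (c).
Large tiles exist by Claim~1(i).
Let $s<n$ and $g\in G$.
The $3n+1$ sets $T_srg$, $r\in R_s$, are disjoint subsets of $Tg$.
By Claim~1(iii), one of them contains no position of a rider.
By construction, that set $T_srg$ meets the domain of a tile of scale at least $s$.
This domain is a union of right translates of $T_s$, so it contains a set $T_sg'$ that meets $T_srg$.
Then
\[
T_sg'\subseteq T_sT_s^{-1}T_srg\subseteq T_{s+1}g.
\]

Next we count the types.
If $\Delta$ is finite, then $|\Theta|\le n+|Q'|$.
Suppose that $\Delta$ is infinite.
For any point of $Z(\Gamma')$, the sets $Mc$, where $c$ runs through its markers in $B^3$, are disjoint subsets of $B^4$.
By~\eqref{eq:growth}, there are $O(1)$ such markers.
A large type is thus a subset of $Q'\times B^3$ of bounded cardinality.
In both cases,
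\begin{equation}\label{eq:types}
|\Theta|\le(2|M|)^{O(1)}.
\end{equation}

\medskip
\noindent\textbf{Step 4: Random patterns.}
A \emph{test} is a sequence $(\tau_l,g_l,U_l)_{l=1}^m$ with $1\le m\le n$, where $\tau_l\in\Theta$, $g_l\in T$, and $U_l\subseteq Z(\Gamma)$ is determined by $P$.
An element $a\in A$ is \emph{admissible} for the test if, for every $\tau\in\Theta$,
\begin{equation}\label{eq:admissible}
\bigcap_{l\,:\,\tau_l=\tau}(ag_l)^{-1}U_l\ne\varnothing .
\end{equation}
Here an empty intersection means $Z(\Gamma)$.

\medskip
\noindent\textbf{Claim 2.}
If $|M|$ is large enough, there are points $\zeta_\tau\in Z(\Gamma)$, $\tau\in\Theta$, with the following property.
For every test with at least $|M|/|S|$ admissible elements, some $a\in A$ satisfies
\[
ag_l\zeta_{\tau_l}\in U_l\qquad(1\le l\le m).
\]

\begin{proof}[Proof of Claim 2]
For each $\tau$, form a random set $\omega_\tau\subseteq Q\times G$ by including each vertex with probability $1/2$.
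All choices are independent.

Fix a test as in the claim.
For each admissible $a$ and each $\tau$, fix a point $y_{a,\tau}$ of the set in~\eqref{eq:admissible}.
Let $\mathcal E_a$ be the event that
\[
\omega_{\tau_l}|_{D^2Pag_l}=y_{a,\tau_l}|_{D^2Pag_l}\qquad(1\le l\le m).
\]
These requirements are consistent, so $\mathcal E_a$ has probability at least $2^{-n|Q||D^2P|}$.
The event depends only on vertices with positions in $\bigcup_lD^2Pag_l$.
For a given $a$, this set meets the corresponding set for $a'$ for at most $n^2|D^2P|^2$ elements $a'$, including $a$ itself.
A greedy choice therefore gives at least $|M|/(|S|n^2|D^2P|^2)$ admissible elements whose events depend on disjoint sets of vertices.
Hence the probability that no $\mathcal E_a$ occurs is at most $\exp(-\theta|M|)$, where $\theta>0$ does not depend on $M$ or on the test.

By~\eqref{eq:growth} and~\eqref{eq:types}, there are at most $(2|M|)^{O(1)}$ tests.
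For large $|M|$ we can thus fix an outcome in which some $\mathcal E_a$ occurs for every test under consideration.
The vertices of $\omega_\tau$ with no neighbour in $\omega_\tau$ form an independent set.
Extend it to $\zeta_\tau\in Z(\Gamma)$.
If $\mathcal E_a$ occurs, then $y_{a,\tau_l}|_{DPag_l}\subseteq\zeta_{\tau_l}$.
By Lemma~\ref{lem:mis}(1), the points $\zeta_{\tau_l}$ and $y_{a,\tau_l}$ agree on $Pag_l$.
Since $U_l$ is determined by $P$, we obtain $ag_l\zeta_{\tau_l}\in U_l$.
\end{proof}

From now on, $M$ and the points $\zeta_\tau$ are fixed as in Claim~2.

\medskip
\noindent\textbf{Step 5: The map $\phi$.}
For $z\in Z(\Gamma')$, let $I(z)\subseteq Q\times G$ consist of
\begin{itemize}
\item the riders of the vertices of $z$, and
\item for each tile $(\tau,c)$ of $z$, the vertices $(q,h)\in\zeta_\tau c$ with $Dh\subseteq T_{s(\tau)}c$.
\end{itemize}
The riders form an independent set by (E2), and each $\zeta_\tau c$ is independent.
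The neighbours of a vertex contributed by a tile have positions in the domain of that tile, which avoids the riders and all other domains.
Thus $I(z)$ is independent.

We extend $I(z)$ in finitely many rounds, indexed in a fixed order by the pairs $(q,\alpha)$, where $q\in Q$ and $\alpha$ is a possible value of $\chi_z$.
In the round $(q,\alpha)$, add all vertices $(q,h)$ with $\chi_z(h)=\alpha$ that have no neighbour in the current set.
By~\eqref{eq:colouring}, each round preserves independence.
Every vertex is examined in some round, so the result is a maximal independent set $\phi(z)$.

In Steps~3 and~5, each decision at a position $h$ follows a fixed rule that inspects finitely many positions of $Hh$.
Hence $\phi$ is continuous and equivariant, and the second half of (b) holds.

If a tile $(\tau,c)$ of $z$ covers $T_0g=D^2PAg$, then $(\zeta_\tau c)|_{DPAg}\subseteq\phi(z)$.
Lemma~\ref{lem:mis}(1) gives
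\begin{equation}\label{eq:display}
\phi(z)|_{PAg}=(\zeta_\tau c)|_{PAg}.
\end{equation}
Since $e\in A$, this proves (d).

\medskip
\noindent\textbf{Step 6: Verification of the remaining properties.}

\emph{Property} (a).
Let $J=\{(q_l,h_l):1\le l\le m\}$ with $m=|J|\le n$.
We choose distinct $b_1,\dots,b_m\in R$ successively, so that for $c_l=b_l^{-1}h_l$ the set $Tc_l$ avoids the earlier sets $Tc_{l'}$ and all points $h_{l'}$ with $l'\ne l$.
By~\eqref{eq:R}, each earlier set and each such point excludes at most one value of $b_l$.
Together with the values already used, at most $3(n-1)<|R|$ values are excluded.
The vertices $(l,q_l,b_l;c_l)$ then form an independent set $J'$ whose set of riders is $J$.
Hence $\phi([J'])\subseteq[J]$.

\emph{Property} (e).
Write $t_l=(\tau_l,c_l)$ and $g_l=gc_l^{-1}$.
Since $t_l$ covers $\{g\}$, we have $g_l\in T$, so $(\tau_l,g_l,U_l)_l$ is a test.

Suppose that $l\ne l'$ and $\tau_l=\tau_{l'}$.
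Then $g_lg_{l'}^{-1}$ is conjugate to $c_l^{-1}c_{l'}\notin E$.
Hence any conjugate of $g_lg_{l'}^{-1}$ that lies in $K$ belongs to $P\setminus\Delta$.
By Lemma~\ref{lem:switching}, for each $\mu\in M$ at most $|P|$ elements $\sigma\in S$ satisfy
\[
(\sigma\mu g_l)(\sigma\mu g_{l'})^{-1}\in K.
\]
As $|S|>n^2|P|$, for each $\mu$ some $\sigma$ avoids this for all such pairs $l,l'$.
Then $\sigma\mu$ is admissible, because $K$ is a mixing set.
One $\sigma$ serves at least $|M|/|S|$ elements $\mu$, so Claim~2 applies.
Let $a\in A$ be the element it provides.
By~\eqref{eq:display}, the point $ag\phi(z_l)$ agrees on $P$ with $ag(\zeta_{\tau_l}c_l)=ag_l\zeta_{\tau_l}\in U_l$.
Thus $h=ag$ is as required.

\emph{Property} (f).
If $\Delta$ is trivial, then $E=W=\{e\}$ and the hypothesis says that $z\subseteq z'$.
Maximality gives $z=z'$.

Suppose that $\Delta$ is infinite.
For each marker $c$ of $z$, there is $k_c\in E$ such that $ck_c$ is a marker of $z'$ and
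\begin{equation}\label{eq:local_offset}
z|_{B^3c}=(k_cz')|_{B^3c}.
\end{equation}
Let $c'\in B^3c$ be a marker of $z$.
By~\eqref{eq:local_offset}, $c'k_c$ is a marker of $z'$, and so is $c'k_{c'}$.
For every $k\in E$ we have
\[
c'=(c'k^{-1}c'^{-1})\,c'k\in Ec'k\subseteq Tc'k.
\]
The large tiles of $z'$ at these two markers therefore overlap, and hence $k_c=k_{c'}$.

For each $h\in H$, choose a marker $c(h)\in Bh$ of $z$.
If $h'\in Bh$, then $c(h')\in B^3c(h)$.
Since $B$ generates $H$, the element $k=k_{c(h)}$ does not depend on $h$.
As $h\in Bc(h)$, equation~\eqref{eq:local_offset} gives $z|_H=(kz')|_H$.
\end{proof}

\section{Orbit closures of pairs and of closed sets}\label{sec:limit}

We now iterate Proposition~\ref{prop:step} and prove Theorem~\ref{thm:main}.
Fix a metrizable minimal $G$-flow $Y_0$ and a basis $(O_i)_{i\ge1}$ of non-empty open subsets of $Y_0$.
Fix also finite sets $e\in G_1\subseteq G_2\subseteq\cdots$ with union $G$.

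\subsection{The inverse limit}

Let $\Gamma_1$ be any $G$-graph.
Suppose that the subshifts $Z_i=Z(\Gamma_i)$ for $i\le j$, and the maps $\phi_i\colon Z_{i+1}\to Z_i$ for $i<j$, have been constructed.
Partition $Z_j$ according to the restrictions to $G_j$ of a point and of its images in $Z_1,\dots,Z_{j-1}$.
Call this finite clopen partition $\mathcal P_j$.

For each $U\in\mathcal P_j$, choose a finite independent set $J_U$ with $[J_U]\subseteq U$.
For each $i\le j$, Theorem~\ref{thm:scp} and Lemma~\ref{lem:mis}(2) provide a finite set $F_{U,i}\subseteq G$ such that
\[
F_{U,i}^{-1}O_i=Y_0\qquad\text{and}\qquad J_UF_{U,i}\text{ is independent.}
\]
Choose an integer $n_j>j$ that exceeds all earlier $n_i$ and all the numbers $|J_UF_{U,i}|$.
In particular, $n_j\ge|J_U|$.
Choose a finite set $P_j\supseteq G_j$ that determines every member of $\mathcal P_j$ and, if $j>1$, contains a generating set of $H_{j-1}$.
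Apply Proposition~\ref{prop:step} to $(\Gamma_j,P_j,n_j)$.
This gives $\Gamma_{j+1}$, $\phi_j$, $H_j$, and a tile system on $Z_{j+1}$ with shapes $T^{(j)}_s$.

Define
\[
X=\Bigl\{(x_j)_{j\ge1}\in\prod_jZ_j:\phi_j(x_{j+1})=x_j\text{ for all }j\Bigr\},
\qquad \pi_j(x)=x_j .
\]
This is a non-empty, compact, metrizable, zero-dimensional $G$-flow.
The tiles of $x_{j+1}$ will be called the \emph{$j$-tiles} of $x$.

Fix a compatible metric $\rho$ on $X$.
The largest diameter $\varepsilon_j$ of a set $\pi_j^{-1}(U)$, $U\in\mathcal P_j$, tends to $0$.
By Proposition~\ref{prop:step}(d),
\begin{equation}\label{eq:common_tile}
\rho(gx,gx')\le\varepsilon_j\quad\text{if $x$ and $x'$ have a common $j$-tile covering }T_0^{(j)}g.
\end{equation}

\begin{lemma}\label{lem:mixing}
If $J$ is an independent set of $\Gamma_j$ with $|J|\le n_j$, then $\pi_j^{-1}[J]\ne\varnothing$.
Moreover, any non-empty open sets $U_1,\dots,U_m\subseteq X$ have a mixing set.
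\end{lemma}

\begin{proof}
Starting from $J^{(j)}=J$, Proposition~\ref{prop:step}(a) gives independent sets $J^{(i)}$, $i\ge j$, with $\phi_i([J^{(i+1)}])\subseteq[J^{(i)}]$.
An inverse limit of non-empty compact sets is non-empty, which proves the first assertion.

For large $i$, each $U_l$ contains $\pi_i^{-1}[J_U]$ for some $U\in\mathcal P_i$.
Fix such an $i$, and choose $j\ge i$ with $n_j\ge mn_i$.
By Proposition~\ref{prop:step}(a), there are independent sets $J_l$ of $\Gamma_j$ with $|J_l|\le n_i$ and $\pi_j^{-1}[J_l]\subseteq U_l$.
Let $F$ be the set of their positions, let $D$ be a range of $\Gamma_j$, and put $K=F^{-1}DF$.
If $g_lg_{l'}^{-1}\notin K$ for distinct $l,l'\in I$, then $\bigcup_{l\in I}J_lg_l$ is independent and has at most $n_j$ elements.
The first assertion and Lemma~\ref{lem:mis}(2) give $\bigcap_{l\in I}g_l^{-1}U_l\ne\varnothing$.
\end{proof}

Mixing is also needed for the classification of orbit closures.
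It makes the set $E$ in the next lemma independent of $j$.

\begin{lemma}\label{lem:independence}
Let $U_1,\dots,U_m\subseteq X$ be non-empty and clopen.
There is a normal set $E$ such that the following holds for all sufficiently large $j$.
Suppose that $t_l$ is a $j$-tile of $x^l\in X$ for $1\le l\le m$, that these tiles cover a common right translate of $T_0^{(j)}$, and that $t_l$ and $t_{l'}$ are not $E$-close for $l\ne l'$.
Then some $h\in G$ satisfies $hx^l\in U_l$ for all $l$.
\end{lemma}

\begin{proof}
Let $K$ be a mixing set for $U_1,\dots,U_m$, and let $E\supseteq K\cap\Delta$ be a normal set.
For large $j$, we have $m\le n_j$, $K\subseteq P_j$, and $U_l=\pi_j^{-1}(U_l')$, where $U_l'$ is a union of members of $\mathcal P_j$.
The set $K$ is also a mixing set for $U_1',\dots,U_m'$.
Now apply Proposition~\ref{prop:step}(e).
\end{proof}

\begin{proposition}\label{prop:basic}
The flow $X$ is a free minimal Cantor flow, topologically mixing of all orders, and $X\perp Y_0$.
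\end{proposition}

\begin{proof}
Freeness follows from Proposition~\ref{prop:step}(b), and mixing from Lemma~\ref{lem:mixing}.
Minimality is the case $m=1$ of Lemma~\ref{lem:independence}.
The space $X$ is infinite because the action is free.
An infinite minimal flow has no isolated points, so $X$ is a Cantor space.

For disjointness we follow the synchronization argument of~\cite{GTWZ21,LY26}.
Let $V\subseteq X$ be non-empty and open, and let $i\ge1$.
Choose $j\ge i$ and $U\in\mathcal P_j$ with $\pi_j^{-1}(U)\subseteq V$.
By Lemma~\ref{lem:mixing}, applied to $J_UF_{U,i}$, the open set $V'=\bigcap_{f\in F_{U,i}}f^{-1}V$ is non-empty.
Given $(x,y)\in X\times Y_0$, choose $h$ with $hx\in V'$, and then $f\in F_{U,i}$ with $fhy\in O_i$.
Then $fh(x,y)\in V\times O_i$.
Hence $X\times Y_0$ is minimal.
\end{proof}

\subsection{Pairs of points}

\begin{proposition}\label{prop:pairs}
Suppose that the orbit of $(x,x')$ is not dense in $X\times X$.
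Then $x\in\Delta x'$ in each of the following cases:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(x,x')$ is a minimal point of $X\times X$;
\item $\Delta$ is trivial or infinite.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_1\times U_2$ be a non-empty clopen rectangle that the orbit misses, and take $E$ from Lemma~\ref{lem:independence}.
Let $j$ be sufficiently large, and let $(\tau,c)$ be a large $j$-tile of $x$.
It covers $T_1^{(j)}c$.
By Proposition~\ref{prop:step}(c), some $j$-tile of $x'$ covers a set $T_0^{(j)}g\subseteq T_1^{(j)}c$.
By Lemma~\ref{lem:independence}, the two tiles are $E$-close.
Thus, for all sufficiently large $j$,
\begin{equation}\label{eq:matched}
\text{every large $j$-tile of $x$ is $E$-close to a $j$-tile of $x'$.}
\end{equation}

(1) By~\eqref{eq:matched}, there are $k_j\in E$ and a large $j$-tile $(\tau_j,c_j)$ common to $x$ and $k_jx'$.
By~\eqref{eq:common_tile},
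\[
\rho\bigl(c_jx,\,(c_jk_jc_j^{-1})c_jx'\bigr)\le\varepsilon_j .
\]
Since $E$ is finite and conjugation-invariant, the orbit closure of $(x,x')$ meets the closed invariant set $\{(ky,y):k\in E,\ y\in X\}$.
Being minimal, it is contained in that set.

(2) For all sufficiently large $j$ we have $E\subseteq P_j$.
By~\eqref{eq:matched} and Proposition~\ref{prop:step}(f), there is $k_j\in E$ such that $x_{j+1}$ and $k_jx'_{j+1}$ agree on $H_j$.
For $i\le j$, the group $H_j$ is a union of right cosets of $H_i$.
Proposition~\ref{prop:step}(b) and equivariance therefore show, by downward induction on $i$, that $x_i$ and $k_jx_i'$ agree on $H_j$ for every $i\le j$.
Some $k\in E$ equals $k_j$ for infinitely many $j$, and the groups $H_j$ increase to $G$.
Hence $x=kx'$.
\end{proof}

\subsection{Closed sets and the proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:closed_sets}
For every $C\in\Hyp(X)$, the orbit closure $\mathcal O$ of $C$ in $\Hyp(X)$ contains $X$ or a finite subset of a $\Delta$-orbit.
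\end{proposition}

\begin{proof}
Suppose that $X\notin\mathcal O$.
Then there are non-empty clopen sets $U_1,\dots,U_m$ such that no translate of $C$ meets all of them.
Take $E$ from Lemma~\ref{lem:independence}.
Fix a sufficiently large $j$ with $n_j\ge m$, and write $T_s$ for $T_s^{(j)}$.

We select points $x^1,\dots,x^l\in C$ and $j$-tiles $t_i=(\tau_i,c_i)$ of $x^i$, no two of them $E$-close, that cover a common set $T_{m-l}g$.
For $l=1$, take any point of $C$ and one of its large tiles.
Suppose that $l<m$, and that some $x\in C$ has no $j$-tile that is $E$-close to any of $t_1,\dots,t_l$.
By Proposition~\ref{prop:step}(c), some $j$-tile $t_{l+1}$ of $x$ covers a set $T_{m-l-1}g'\subseteq T_{m-l}g$.
We then continue with $x^{l+1}=x$, and with $g'$ in place of $g$.

If the selection reached $l=m$, Lemma~\ref{lem:independence} would give a translate of $C$ meeting every $U_i$.
It therefore stops at some $l<m$.
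At that stage, every $x\in C$ has a $j$-tile $(\tau_i,c_ik)$ with $i\le l$ and $k\in E$.
Then $kx$ and $x^i$ have the common tile $t_i$, which covers $T_0g$.
By~\eqref{eq:common_tile},
\[
\rho\bigl((gkg^{-1})gx,\,gx^i\bigr)\le\varepsilon_j .
\]
Thus $gC\subseteq EV_j$, where $V_j$ is a union of fewer than $m$ closed balls of radius $\varepsilon_j$.
Neither $E$ nor $m$ depends on $j$.
Letting $j\to\infty$ along a subsequence, we find a finite set $\{y_1,\dots,y_r\}\in\mathcal O$.

Choose a minimal point $(w_1,\dots,w_r)$ in the orbit closure of $(y_1,\dots,y_r)$ in $X^r$.
Then $\{w_1,\dots,w_r\}\in\mathcal O$.
Each $(w_i,w_1)$ is a minimal point of $X\times X$.
Its orbit is not dense, since $X\times X$ is not minimal.
Proposition~\ref{prop:pairs}(1) gives $w_i\in\Delta w_1$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y_0$ be the prescribed flow, and construct $X$ as above.
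In view of Proposition~\ref{prop:basic}, only (1) and (2) remain.
By Lemma~\ref{lem:finite_index}, each $X_F$ is a quasi-factor.
By Proposition~\ref{prop:closed_sets}, every quasi-factor meets $\{X\}$ or some $X_F$, and hence equals it.
This proves (1).
Assertion (2) is Proposition~\ref{prop:pairs}(2).
\end{proof}

\section{Applications to disjointness and prime flows}\label{sec:applications}

In this section, $X$ is any flow with the properties listed in Theorem~\ref{thm:main}.

\subsection{Disjointness}

The passage from joinings to quasi-factors goes back to~\cite{G75,AG77}.
We give a direct argument for the case needed here.

\begin{proof}[Proof of Theorem~\ref{thm:disjoint}]
(1)$\implies$(2).
Let $\Lambda\subsetneq X\times Y$ be a subflow, and put $\Lambda[y]=\{x:(x,y)\in\Lambda\}$.
The set of $y$ with $\Lambda[y]\ne\varnothing$ is closed and invariant, and so is the set of $y$ with $\Lambda[y]=X$.
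By minimality of $Y$, every $\Lambda[y]$ is a non-empty proper subset of $X$.

Fix $y_0\in Y$.
Let $Y^*$ be a minimal subflow of the orbit closure of $(y_0,\Lambda[y_0])$ in $Y\times\Hyp(X)$.
Every $(y,C)\in Y^*$ satisfies $C\subseteq\Lambda[y]$.
Hence the projection of $Y^*$ to $\Hyp(X)$ is a quasi-factor other than $\{X\}$.
By Theorem~\ref{thm:main}(1), it is some $X_F$.

It remains to show that $Y^*\to Y$ is highly proximal.
Let $(y,C)\in Y^*$, and choose a net with $g_i(y_0,\Lambda[y_0])\to(y,C)$.
If $(g_iy_0,C_i)\in Y^*$, then $C_i\subseteq g_i\Lambda[y_0]$.
Every cluster point of $(C_i)$ is therefore a member of $X_F$ contained in $C$.
All members of $X_F$ have $|F|$ points, so this cluster point equals $C$.
Consequently, the fibre over $g_iy_0$ eventually lies in any given neighbourhood of $(y,C)$.

(2)$\implies$(1) and (3)$\implies$(1).
Let $\psi\colon Y^*\to Y$ be the highly proximal extension.
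In both cases, $X\times Y^*$ has a proper subflow $\Lambda^*$.
Under (2), take $\{(x,y^*):x\in\beta(y^*)\}$, where $\beta\colon Y^*\to X_F$ is the factor map.
Under (3), take the fibre product over the common factor.
The set $\Lambda^*$ misses a non-empty open rectangle $U\times O$, and $O$ contains a fibre $\psi^{-1}(y)$.
The image of $\Lambda^*$ in $X\times Y$ is then a subflow missing $U\times\{y\}$.

(2)$\implies$(3).
If $\Delta$ is central, then $x\mapsto Fx$ is a factor map from $X$ onto the infinite flow $X_F$.
If $\Delta$ is also torsion-free, then $G$ has no non-trivial finite normal subgroup, and $X$ is prime by Proposition~\ref{prop:factors} below.
The common factor is then $X$.
\end{proof}

\subsection{Prime flows}

\begin{proposition}\label{prop:factors}
Suppose that $\Delta$ is trivial or infinite.
Then the closed invariant equivalence relations on $X$ are $X\times X$ and the orbit relations of the finite normal subgroups of $G$.
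\end{proposition}

\begin{proof}
The listed relations are closed and invariant.
Conversely, let $\mathcal R\ne X\times X$ be a closed invariant equivalence relation.
By Theorem~\ref{thm:main}(2), every pair in $\mathcal R$ has the form $(x,kx)$ with $k\in\Delta$.
For $k\in\Delta$, the set $\{x:(x,kx)\in\mathcal R\}$ is closed and invariant under $C_G(k)$.
By Lemma~\ref{lem:finite_index}, it is empty or equal to $X$.
Thus $\mathcal R$ is the orbit relation of the normal subgroup
\[
L=\{k\in\Delta:(x,kx)\in\mathcal R\text{ for all }x\in X\}.
\]
If $L$ were infinite, strong mixing would make $\mathcal R$ dense in $X\times X$.
Hence $L$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
(1)$\implies$(3).
The normal subgroup $\Delta$ is trivial or infinite, so $X$ is prime by Proposition~\ref{prop:factors}.
Choose a clopen set $\varnothing\ne U\subsetneq X$.
The map $y\mapsto\one_{N_G(y,U)}$ from $X$ to $2^G$ is continuous, equivariant, and non-constant.
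It is therefore an isomorphism onto its image.
Take $A=N_G(x,U)$ for any $x\in U$.

(3)$\implies$(2).
A free flow is faithful.

(2)$\implies$(1).
Let $Y$ be a faithful prime flow, and let $L$ be a finite normal subgroup.
Since $G$ is infinite, $Y$ is infinite, and the factor $Y/L$ is non-trivial.
Hence $Y\to Y/L$ is injective.
Thus $L$ acts trivially, and $L=\{e\}$.
\end{proof}

\subsection{Groups with infinite conjugacy classes}

The following consequence strengthens the proximality theorems of~\cite{FTV19,GTWZ21}.

\begin{corollary}\label{cor:icc}
For a countably infinite group $G$, the following assertions are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $G$ is ICC.
\item There is a faithful $G$-flow in which every pair of distinct points has a dense orbit in the square.
\item There is a free minimal Cantor flow with this property, in which the orbit closure of every non-empty closed set contains a singleton or the whole space.
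\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives (1)$\implies$(3), and (3)$\implies$(2) is clear.
Let $Y$ be as in (2), and suppose that $k\in\Delta\setminus\{e\}$.
Choose $y$ with $ky\ne y$.
The orbit closure of $(y,ky)$ lies in the union of the graphs of the finitely many conjugates of $k$.
Since $Y$ is infinite, this union is not $Y\times Y$, a contradiction.
\end{proof}

\begin{remark}
Every countably infinite group has uncountably many pairwise disjoint flows with the properties in Theorem~\ref{thm:main}.
Indeed, given countably many such flows, take $Y_0$ to be a minimal subflow of their product.
The resulting flow is disjoint from each of them.
\end{remark}

\begin{remark}
One case is left open.
Suppose that $\Delta$ is finite and non-trivial.
Then $G/\Delta$ is an infinite ICC group, so $G$ still acts on a Cantor space so that every pair of distinct points has a dense orbit.
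This action has kernel $\Delta$.
We do not know whether such a group always has a \emph{free} flow satisfying the conclusion of Theorem~\ref{thm:main}(2).
Theorem~\ref{thm:main}(1), Theorem~\ref{thm:disjoint}, and Theorem~\ref{thm:prime} do not depend on this question.
\end{remark}

\end{document}
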